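# Bounded isotropic acoustic media that no wave experiment can tell apart

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct distinct isotropic acoustic media, with density and bulk modulus bounded above and below, that have the same hyperbolic Dirichlet-to-Neumann map for all time. They also have the same boundary spectral data and the same scattering data at every frequency. The construction can be placed in any open subset of any host medium, and the two densities can differ almost everywhere in that set. The main tool is a system of Lakes of Wada on which a uniformly elliptic scalar wave equation contains an exact copy of the wave equation on a branching tree.

## 1. Introduction

An *acoustic medium* on an open set $\Omega\subset\mathbb R^d$ consists of a density $\rho$ and a bulk modulus $\kappa$. Both are scalar measurable functions, bounded above and below by positive constants. The pressure satisfies
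$$m\,\partial_t^2p-\operatorname{div}(\gamma\nabla p)=f,\qquad \gamma=1/\rho,\quad m=1/\kappa, \tag{1}$$
and the wave speed is $\sqrt{\kappa/\rho}$.

Blazek, Stolk and Symes [BSS] argue that this is the appropriate class for inversion in materials, such as rock, that are heterogeneous at many scales. They prove that the map from coefficients to data is well defined and differentiable on it. Their work leaves open the basic question: do the data determine the medium? We show that for $d\ge 3$ they do not, even with all exterior sources and receivers and infinite recording time.

### Previous results

*Uniqueness.* Smooth media are determined by the boundary control method of Belishev and Belishev–Kurylev [Be, BK], together with Tataru's unique continuation theorem [Ta]. Building on [SU], Nachman [Na] showed that for $d\geq3$ two frequencies determine a $C^{1,1}$ density and a bounded measurable speed. There are also results for piecewise smooth speeds [CHKU] and under synthetic Ricci curvature bounds [HL].

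At zero frequency, (1) becomes Calderón's problem. There $\gamma$ is determined if it is merely bounded and $d=2$ [AP]. For $d\ge3$, recent preprints obtain uniqueness for $\gamma\in W^{1,2}$ and for $\gamma\in C^{0,\alpha}$ with $\alpha>\sqrt3-1$ [CJLT]; see also [Li].

*Nonuniqueness.* The known examples valid at all frequencies come from changes of variables or from cloaking [GKLU], and need anisotropic or degenerate coefficients. Further anisotropic examples exist for partial data [DKN] and at one fixed frequency [DEHKN].

For uniformly elliptic scalar coefficients, the strongest previous result is the counterexample to Calderón's problem in $\mathbb R^3$ due to OpenAI [OA]. It was extended to all $d\ge 3$, and to $W^{s,p}$ with $sp<1/2$, in [CJLT]. These theorems give equal data at **zero frequency only**. To my knowledge, the wave problem has remained open.

### Results

Write
$$\mathcal E(u,v)=\int_\Omega\gamma\nabla u\cdot\nabla v,\qquad \mathcal M(u,v)=\int_\Omega m\,uv .$$
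Let $O\Subset\Omega$ be open. Call two media *equivalent outside $O$* if they agree outside $O$ and there is a linear bijection $T$ of $H^1(\Omega)$ such that
$$\mathcal E'(Tu,Tv)=\mathcal E(u,v),\qquad \mathcal M'(Tu,Tv)=\mathcal M(u,v),\qquad Tu=u\ \text{ a.e. outside }O. \tag{2}$$
Primes refer to the second medium.

**Theorem 1.** *For each $d\ge3$ there is a constant $C_d$ with the following property. Let $\Omega\subset\mathbb R^d$ be open, let $O\Subset\Omega$ be nonempty and open, and prescribe any medium on $\Omega\setminus O$. It has continuum many distinct extensions to $\Omega$ such that:*

1. *$C_d^{-1}\le\rho,\kappa\le C_d$ on $O$;*
2. *any two of them are equivalent outside $O$;*
3. *all have the same wave speed, and two of them satisfy $\rho\ne\rho'$ and $\kappa\neq\kappa'$ almost everywhere in $O$.*

**Corollary 2.** *The media of Theorem 1 have the following properties.*

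- *(a) With Dirichlet or Neumann boundary conditions, a source supported outside $\overline O$ produces the same wave outside $\overline O$ in all of them, for all time.*
- *(b) If $\Omega$ is bounded and Lipschitz, they have the same Dirichlet-to-Neumann map on $(0,\infty)\times\partial\Omega$ and the same boundary spectral data. For every $\omega\in\mathbb C$, they have the same Cauchy data for $\operatorname{div}(\gamma\nabla u)+\omega^2mu=0$.*
- *(c) If $\Omega$ is a ball and the media are homogeneous on $\mathbb R^d\setminus O$, they have the same scattering amplitude at all frequencies and directions.*

The case $\omega=0$ of (b) recovers the theorem of [OA]. By (a), the acoustic forward map of [BSS] is not injective for any acquisition whose sources and receivers avoid some open set. A least-squares misfit can therefore have continuum many exact global minimizers.

In the plane the medium is determined (Proposition 11). This is a short consequence of [AP], and it completes the answer for $d\ge2$.

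### The idea

The static example of [OA] nests copies of a block whose boundary components carry prescribed flux measures. It then multiplies $\gamma$ by $w^2$, where $w$ is $\gamma$-harmonic off the resulting Cantor set. We borrow this architecture.

The static argument does not extend to waves. It uses that harmonic functions take a single value $u_*$ on the Cantor set, and substitutes $u_*+(u-u_*)/w$. Even if the first property held for waves, the substitution would leave the error $m(w^2-w)\partial_t^2u_*$.

We use two new ingredients. The first is a junction at which many regions share one fractal boundary and send *the same flux measure* to it (Section 3). Nesting such junctions splits the wave equation exactly into an equation on a tree and a remainder that vanishes on the Cantor set.

The second is to compare two factors $w_+$ and $w_-$ that are exchanged by a symmetry of the tree (Section 4). The symmetry identifies the tree parts, and multiplication by $w_+/w_-$ identifies the remainders. This is a transplantation in the spirit of Buser and Bérard [Bu, Bé]; for nonuniqueness on graphs see [KS].

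Lakes of Wada with geometric control in dimensions $d\ge3$ also appear in [PW]. Designing a scalar coefficient to fit a prescribed potential near a fractal is an idea of David and Mayboroda [DM]. The proof of Theorem 1 does not rely on results from any of these papers.

*Conventions.* We write $\mu(u)=\int u\,d\mu$. The notation $f\asymp g$ means that $f/g$ is bounded above and below by positive constants almost everywhere. A function is *tame* if it is smooth on an open subset of full measure of its domain. PL means piecewise linear.

## 2. Conductors with prescribed flux and no small gradients

### 2.1. Making a flux parallel to a gradient

The next lemma is an elementary case of convex integration (compare [MS]). It is a one-field version of the scalarization in [OA], with two-sided pointwise gradient bounds added. We need those bounds to construct $m$.

**Lemma 3.** *Let $D\subset\mathbb R^d$ be bounded and open. Let $s$ be a tame Lipschitz function and $J$ a bounded tame field on $D$, with $\operatorname{div}J=0$ and $\operatorname{ess\,inf}J\cdot\nabla s>0$. Let $\varepsilon:D\to(0,\infty)$ be continuous.*

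*There are a scalar $\gamma$ and a Lipschitz function $\varphi$ on $\mathbb R^d$, zero off $D$, such that on $D$ we have $|\varphi|\le\varepsilon$, $\gamma\asymp1$ and $|\nabla(s+\varphi)|\asymp1$, and*
$$\int_D\gamma\nabla(s+\varphi)\cdot\nabla u=\int_DJ\cdot\nabla u\qquad\text{for all Lipschitz }u\text{ on }\mathbb R^d.$$

*Proof.* The values of $(\nabla s,J)$ lie in a compact subset of $\{(E,J):E\cdot J>0\}$. Fix $\eta>0$ so that the closed $\eta$-neighbourhood $\mathcal K$ of this subset still lies in $\{E\cdot J>0\}$.

We first describe a modification in a small cube $Q$ of side $r$, near which $s$ and $J$ are smooth. Take its centre as origin and suppose that $(E^0,J^0)=(\nabla s,J)(0)\in\mathcal K$. Let $Q'$ be the concentric cube of side $r/2$.

*Freezing.* Put $F=J-J^0$ and
$$S_{jk}(x)=\int_0^1t^{d-2}\big[F_j(tx)x_k-F_k(tx)x_j\big]\,dt .$$
Then $S$ is antisymmetric, $S=O(r^2)$, and $\sum_k\partial_kS_{jk}=F_j$. Take $\chi\in C_c^\infty(\operatorname{int}Q)$ with $\chi=1$ on $Q'$ and $|\nabla\chi|\le C/r$. Replace $s$ and $J$ by
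$$s-\chi\,(s-s(0)-E^0\cdot x),\qquad J-\operatorname{div}(\chi S).$$
The pair $(\nabla s,J)$ changes by $O(r)$, and now equals $(E^0,J^0)$ on $Q'$.

*Laminating.* Choose orthonormal $\xi_1,\xi_2$ in a plane containing $E^0$ and $J^0$, so that $\xi_1+\xi_2$ bisects the angle between them. The components $E_1,E_2,J_1,J_2$ are positive, with bounds depending only on $\mathcal K$. Label them so that $a_1=J_1/E_1\le a_2=J_2/E_2$, and set
$$\gamma_\pm=a_2\pm\sqrt{a_2^2-a_1a_2}\ \in[a_1/2,\,2a_2].$$
These two numbers have arithmetic mean $a_2$ and harmonic mean $a_1$. Hence, with $e=E_1-J_1/\gamma_+$ and $j=(\gamma_+-a_2)E_2$,
$$J^0\pm j\xi_2=\gamma_\pm(E^0\mp e\xi_1). \tag{3}$$

For $0<\epsilon\ll\eta' r$ put
$$\zeta(x)=\min\{\operatorname{dist}(x\cdot\xi_1,\epsilon\mathbb Z),\ \eta'\operatorname{dist}(x,\mathbb R^d\setminus Q')\}.$$
Replace $s$ and $J$ by
$$s-e\zeta,\qquad J+j(\xi_2\,\partial_{\xi_1}\zeta-\xi_1\,\partial_{\xi_2}\zeta).$$
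On an open set filling at least half of $Q'$ we have $\nabla\zeta=\pm\xi_1$, so $J=\gamma_\pm\nabla s$ there by (3). Call this set *finished*. On it, $\gamma_\pm$ and $|\nabla s|$ have positive upper and lower bounds depending only on $\mathcal K$. Elsewhere in $Q$ the pair has changed by $O(r+\eta')$.

Both changes of $J$ are compactly supported and divergence free in $\mathbb R^d$, so $\int J\cdot\nabla u$ is unchanged. Tameness is preserved.

*Iteration.* At stage $k\ge1$, cover half the measure of the unfinished set by finitely many small disjoint closed cubes in its open smooth part, and modify the pair in each. Choose the parameters so that $s$ changes by at most $2^{-k}\varepsilon$, and so that the pair changes by at most $2^{-k}\eta$ wherever it remains unfinished. Unfinished values then stay in $\mathcal K$.

The unfinished measure decays geometrically, and finished sets are never altered again. Thus the pairs are uniformly bounded and eventually constant at almost every point, while the functions converge uniformly. Dominated convergence completes the proof. ∎

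### 2.2. Ducts

Let $\Sigma$ be a finite simplicial complex made of $(d-1)$-simplices. Assume that any two are joined by a chain in which consecutive simplices share a $(d-2)$-face.

A *duct* is a compact polyhedron $X\subset\mathbb R^d$ together with a tame bi-Lipschitz homeomorphism $\Phi:\Sigma\times[0,1]\to X$ that is PL on $\Sigma\times\{0\}$ and $\Sigma\times\{1\}$. The images of these two sets are required to lie in $\partial X$, and are called the *inlet* and the *outlet*. The *level* $s:X\to[0,1]$ is the last component of $\Phi^{-1}$.

**Lemma 4.** *Let $\mu_0$ and $\mu_1$ be probability measures on the inlet and outlet of a duct $X$, with positive densities that are constant on finitely many polyhedral pieces. There are a scalar $\gamma\asymp1$ and a Lipschitz function $\theta$ on $X$ such that $\theta=s$ on $\partial X$, $0<\theta<1$ in the interior, $|\nabla\theta|\asymp1$, and*
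$$\int_X\gamma\nabla\theta\cdot\nabla u=\mu_1(u)-\mu_0(u)\qquad\text{for all Lipschitz }u .$$

*Proof.* Pull the measures back to densities $a_0,a_1$ on $\Sigma$, and subdivide so that both are constant on each simplex.

Let $S$ be a simplex, $F$ a facet of it, and $v$ the opposite vertex. By the divergence theorem, the field $V(x)=(x-v)/((d-1)|S|)$ satisfies
$$\int_SV\cdot\nabla u=\operatorname{mean}_Fu-\operatorname{mean}_Su.$$
Combining such fields along chains of simplices gives a piecewise affine tangent field $V$ on $\Sigma$ with $\int_\Sigma V\cdot\nabla u=\int_\Sigma(a_1-a_0)u$.

On $\Sigma\times[0,1]$ put $\widetilde J=(V,(1-s)a_0+sa_1)$. Integration by parts in $s$ gives
$$\int\widetilde J\cdot\nabla u=\int_\Sigma a_1u(\cdot,1)-\int_\Sigma a_0u(\cdot,0).$$
The field $J=(D\Phi\,\widetilde J/|\det D\Phi|)\circ\Phi^{-1}$ is bounded and tame, and $\int_XJ\cdot\nabla u=\mu_1(u)-\mu_0(u)$. Moreover $J\cdot\nabla s\asymp1$. Apply Lemma 3 on $\operatorname{int}X$ with $\varepsilon=\frac12\min(s,1-s)$, and set $\theta=s+\varphi$. ∎

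**Lemma 5.** *Suppose a box $Y$ meets a duct $X$ exactly in a $(d-1)$-dimensional box $F\subset\partial Y$ contained in the outlet. Suppose also that $F$ is a facet of a box $Y^-\subset X$ that meets $\partial X$ only in the outlet.*

*Then $X\cup Y$ is a duct. Its outlet is obtained by replacing $F$ with $\overline{\partial Y\setminus F}$, and its level is unchanged on the rest of the boundary.*

*Proof.* We use three standard facts [RS, Chapters 1 and 3]:

- The closed complement of a PL ball in a PL sphere of the same dimension is a PL ball.
- Two PL $d$-balls meeting in a $(d-1)$-ball of their boundaries form a PL ball.
- A PL homeomorphism between the boundaries of two PL balls extends to the balls.

Choose a PL homeomorphism $F\to\overline{\partial Y\setminus F}$ fixing $\partial F$. Extend it by the identity over $\partial Y^-$, then to a PL homeomorphism $Y^-\to Y^-\cup Y$, and then by the identity over the rest of $X$. Compose the result with $\Phi$. ∎

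## 3. The junction

From now on $d\ge3$, unless stated otherwise. Fix an even $L$ with $(L/2-1)^d\ge L^{d-1}$, and put
$$\lambda=1/L,\qquad N=L^{d-1}.$$
Then $N$ is even, $N\ge d$, and $N\lambda^{d-1}=1$.

Let $P=[0,1]^d$. Choose $N$ distinct cubes $P_1,\dots,P_N$ of the form $\lambda(a+P)$ with $a\in\{1,3,\dots,L-3\}^d$, and put $P_0=\overline{\mathbb R^d\setminus P}$. Let $\sigma_i$ be normalized surface measure on $\partial P_i$, for $0\le i\le N$.

**Proposition 6.** *There exist pairwise disjoint connected open sets $U_i\supset P_i$, Lipschitz functions $h_i$ on $\mathbb R^d$, a scalar $\gamma\asymp1$, an exponent $\beta\in(0,1)$, and a single probability measure $\nu$ on $\Gamma=\mathbb R^d\setminus\bigcup_iU_i$, with the following properties. Writing $D_i=U_i\setminus P_i$:*

- **(J1)** *$|\Gamma|=0$. Also $h_i=1$ on $P_i$, $0<h_i<1$ on $D_i$, and $h_i=0$ off $U_i$.*
- **(J2)** *$|\nabla h_i|\asymp h_i^\beta$ on $D_i$.*
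- **(J3)** *For every Lipschitz $u$ and every $i$,*
$$\int_{D_i}\gamma\nabla h_i\cdot\nabla u=\sigma_i(u)-\nu(u).$$

We call the $D_i$ *lakes*. They are grown in layers, and each layer is a union of ducts. All distances in this section are $\ell^\infty$ distances, and $[A]_r=\{x:\operatorname{dist}(x,A)\le r\}$.

### Step 1. Grids

Fix an integer $b>2d(2N+4)^{d-1}$ and set
$$R=2b(N+2),\qquad M=2R,\qquad v=2dR^{d-1},\qquad n=2^d(R^d-v)=M^{d-1}(M-4d).$$
The choice of $b$ gives $v<b^d$.

Put $\ell_k=M^{-k}/(2L)$. A *$k$-cell* is a closed cube of the grid $\ell_k\mathbb Z^d$, and a *$k$-block* is a closed cube of the grid $2\ell_k\mathbb Z^d$. Two cubes are *adjacent* if they share a facet. Each $k$-cell has exactly one vertex in $2\ell_k\mathbb Z^d$, called its *corner*.

On a $k$-cell we use the coordinates
$$y_j=\frac{\operatorname{dist}(x_j,2\ell_k\mathbb Z)}{2\ell_{k+1}}\in[0,R].$$
The corner is $y=0$, and the $(k+1)$-blocks are the unit lattice cubes. The coordinates of adjacent cells are mirror images of each other.

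We construct sets $A_i^0\subset A_i^1\subset\cdots$, starting from $A_i^0=P_i$. A $k$-cell is *active* if it is contained in no $A_i^k$. An active cell that meets $A_i^k$ is an *$i$-shore*. We maintain two properties.

- **(I1)** The sets $A_0^k,\dots,A_N^k$ are pairwise disjoint. Each is a union of $k$-blocks and one-dimensional edges of $k$-blocks.
- **(I2)** For $k\ge1$, each active $(k-1)$-cell contains exactly $n$ active $k$-cells. They are connected under adjacency and include an $i$-shore for every $i$.

For $k=0$, (I1) holds. The active $0$-cells, $n_0$ in number, are connected under adjacency and include an $i$-shore for every $i$.

A block or edge that meets a cell contains its corner. So each cell meets at most one $A_i^k$. A cell that misses $A_i^k$ is at distance at least $\ell_k$ from it. On an $i$-shore,
$$\frac{\operatorname{dist}(x,A_i^k)}{2\ell_{k+1}}=\delta(y):=\min_{I\in\mathcal I}\ \max_{j\in I}y_j. \tag{4}$$
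Here $\mathcal I$ is a nonempty family of nonempty subsets of $\{1,\dots,d\}$: a block or edge of $A_i^k$ contributes $I$ if it meets the cell in the face $\{y_j=0,\ j\in I\}$.

A finite connected graph with some marked vertices has a spanning forest with exactly one marked vertex in each tree. Therefore, for each $i$, we can partition the active $k$-cells into *$i$-territories*. Each territory $\tau$ comes with a spanning tree of adjacencies and contains exactly one $i$-shore, its *root*. For $k\ge1$ we use (I2) to keep each territory inside one $(k-1)$-cell. Write $|\tau|$ for the number of cells in $\tau$.

### Step 2. The next generation

Put $t_i=2b(i+1)$. The *$i$-hub* of an active $k$-cell is the point $y=(t_i,\dots,t_i)$. Define $A_i^{k+1}$ as the union of four kinds of pieces.

**(a) Thickening.** Take $[A_i^k]_{4\ell_{k+1}}$. In an $i$-shore this is $\{\delta\le2\}$.

**(b) Segments.** For each edge of the spanning tree of each $i$-territory, join the $i$-hubs of the two cells by a straight segment. It is perpendicular to their common facet.

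**(c) Root paths.** In each $i$-shore choose an inclusion-minimal $I\in\mathcal I$. Starting at the $i$-hub, lower the coordinates indexed by $I$ one at a time. Lower all but the last to $1$, and the last to $2$. By minimality, this path meets $\{\delta\le2\}$ only at its endpoint.

**(d) Ballast.** In an active cell $Q$, the thickenings cover some number $v(Q)\le v$ of $(k+1)$-blocks. Write $v-v(Q)=\sum_{i<d}e_ib^i$ in base $b$. For each $i<d$ with $e_i\ne0$, add to $A_i^{k+1}$ the box
$$(t_i,\dots,t_i)+[0,b]^i\times[0,e_i]\times[0,1]^{d-1-i}.$$
The only purpose of ballast is to equalize the number of active subcells.

*Verification of (I1).* All the pieces are unions of $(k+1)$-blocks and their edges. The thickenings are mutually disjoint, because the $A_i^k$ are at least $2\ell_k$ apart.

Fix an active cell. Every point of a piece (b)–(d) with index $i$ has at least $d-1$ coordinates in $[t_i,t_i+b]$, with the value $1$ also allowed if the cell is an $i$-shore. These sets of values are disjoint for different $i$. Since $2(d-1)>d$, pieces with different indices cannot meet. This is the essential use of $d\ge3$.

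In a shore, the root path has the same index as the thickening. It remains to check that segments and ballast avoid the thickening. In fact $\delta\ge2b$ on them. The only possible exception is a segment heading for a facet $\{y_j=0\}$ with $\{j\}\in\mathcal I$. Such a facet belongs to a block of one of the $A_{i'}^k$. The cell across it is then inactive, so no segment heads there.

*Verification of (I2).* Exactly $v$ blocks are removed from each active cell, leaving $n$ active subcells.

Every block outside the thickening can be joined to the block at $(R,\dots,R)$ by increasing coordinates, and such a path avoids the thickening. A ballast box on the way can be bypassed through the connected layer of free blocks that surrounds it. This proves connectedness. Finally, the $i$-hub belongs to $A_i^{k+1}$, so the subcell $[t_i-\frac12,t_i]^d$ is an $i$-shore.

### Step 3. The layers are unions of ducts

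Define
$$W_i^{-1}=P_i,\qquad W_i^k=[A_i^k]_{2\ell_{k+1}}\quad(k\ge0),\qquad U_i=\bigcup_kW_i^k .$$
For fixed $k$, the $W_i^k$ are connected and pairwise disjoint. Also $W_i^k\subset\operatorname{int}W_i^{k+1}$. So the $U_i$ are disjoint connected open sets.

The set $\Gamma$ is covered by the active $k$-cells, whose total volume is $n_0n^k\ell_k^d$. This tends to zero because $n<M^d$. Hence $|\Gamma|=0$.

The first layer $W_i^0\setminus\operatorname{int}W_i^{-1}$ is a cubical shell. By radial scaling it is a duct with inlet $\partial P_i$.

For $k\ge0$ and an $i$-territory $\tau$ of generation $k$, let $X_\tau$ be the part of $W_i^{k+1}\setminus\operatorname{int}W_i^k$ lying in the cells of $\tau$. In the units of the coordinates $y$, with $r=1/M$,
$$X_\tau=\{y\text{ in the root}:1\le\delta(y)\le2+r\}\ \cup\ [G_\tau]_r ,$$
where $G_\tau$ is the union of the pieces (b)–(d) of index $i$ in $\tau$. Call the first set the *collar*.

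The $X_\tau$ cover the layer. The set $[G_\tau]_r$ lies in the interior of the union of the cells of $\tau$. So different $X_\tau$ in one layer meet only where their collars touch cell walls.

**Claim.** *$X_\tau$ is a duct. Its inlet is $\Sigma_\tau=\{\delta=1\}$ in the root, and its outlet is $X_\tau\cap\partial W_i^{k+1}$. Where the collar meets the cell walls, its level is $(\delta-1)/(1+r)$.*

First consider the collar. Divide $[0,R]^d$ into the simplices $\{y_{\pi(1)}\le\dots\le y_{\pi(d)}\}$. On each, $\delta$ equals one of the coordinates, and its vertex values are $0$ and $R$. Simplices that differ by an adjacent transposition share a facet containing both $0$ and $(R,\dots,R)$. Thus $\Sigma_\tau$ cuts each simplex in a $(d-1)$-polytope, and each such facet in a $(d-2)$-polytope. It therefore has the chain property required in Section 2.2.

Let $\psi_s$ be the increasing homeomorphism of $[0,R]$ that is affine on $[0,1]$ and on $[1,R]$, with $\psi_s(1)=1+s(1+r)$. By (4), the map
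$$\Phi(y,s)=(\psi_s(y_1),\dots,\psi_s(y_d)),\qquad y\in\Sigma_\tau,$$
makes the collar a duct with the stated level.

Next consider $G_\tau$. Cells adjacent to the root across a facet $\{y_j=0\}$ have the same corner as the root, so they do not belong to $\tau$. Hence the root path meets the segments only at the hub. So $G_\tau$ is a rectilinear tree whose nodes are the bends of the root path and the hubs, with some hubs enlarged to ballast boxes. Non-incident parts of this tree are at distance at least $1>2r$.

Consequently the part of $[G_\tau]_r$ outside the collar is a tree of boxes: the thickened nodes, and the thin prisms between them. By minimality of $I$, it meets the collar only in the base of the last prism of the root path. That base is a flat piece of $\{\delta=2+r\}$ away from the cell walls.

Attach the boxes one at a time, starting from that prism. Each meets the preceding union exactly in a cross-section of a prism. Lemma 5 applies at every step, and the claim follows.

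### Step 4. A common limiting measure

Let $\sigma_\tau$ be normalized surface measure on $\Sigma_\tau$. Put $\sigma_i^{-1}=\sigma_i$ and, for $k\ge0$,
$$\sigma_i^k=\sum_\tau\frac{|\tau|}{n_0n^k}\,\sigma_\tau ,$$
where the sum is over the $i$-territories of generation $k$. The surfaces $\Sigma_\tau$ tile $\partial W_i^k$. So $\sigma_i^k$ is a probability measure on $\partial W_i^k$ with positive piecewise constant density.

The outlet of $X_\tau$ is the union of the $\Sigma_{\tau'}$ over the next-generation $i$-territories $\tau'$ inside the cells of $\tau$. By (I2), these territories contain $n|\tau|$ cells in total. Hence
$$\sigma_i^k(\text{inlet of }X_\tau)=\sigma_i^{k+1}(\text{outlet of }X_\tau)=\frac{|\tau|}{n_0n^k}. \tag{5}$$

Let $\nu_k$ be normalized Lebesgue measure on the union of the active $k$-cells. One passes from $\nu_k$ to $\nu_{k+1}$ by moving mass a distance at most $\ell_k$. So $\nu_k$ converges weakly to a probability measure $\nu$. For $k\ge1$, one passes from $\nu_k$ to $\sigma_i^k$ by moving mass a distance at most $\ell_{k-1}$. Therefore
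$$\sigma_i^k\rightharpoonup\nu\qquad\text{for every }i. \tag{6}$$
Each point of $U_i$ has a neighbourhood that misses $\partial W_i^k$ for all large $k$. So $\nu$ is supported on $\Gamma$.

### Step 5. Potentials and coefficient

Rescale each duct $X_\tau$ by $\ell_k^{-1}$, and normalize the inlet and outlet measures in (5). Up to translation, only finitely many configurations occur. Indeed $|\tau|\le\max(n,n_0)$, and the remaining data range over finite sets. These data are the spanning tree, the positions of the corners, the root, $\mathcal I$, the root path, the ballast digits, and the integers $|\tau'|\le n$.

Apply Lemma 4 once to each configuration, and once to each initial shell. Transport the resulting functions back to each duct $X$, and call them $\gamma_X$ and $\theta_X$. For a duct between $\partial W_i^k$ and $\partial W_i^{k+1}$, $k\ge-1$, this gives
$$\gamma_X\asymp1,\qquad|\nabla\theta_X|\asymp\ell_k^{-1},\qquad\int_X\gamma_X\nabla\theta_X\cdot\nabla u=\ell_k^{d-2}\big(\mu_1(u)-\mu_0(u)\big),$$
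with constants independent of $X$ and $k$.

Let $a_X\asymp n^{-k}$ be the common mass in (5), with $a_X=1$ for an initial shell. Put $q=M^{d-2}/n$. On $X$ define
$$h_i=q^{k+1}\big(1-(1-q)\theta_X\big),\qquad\gamma=\frac{a_X}{(1-q)\,q^{k+1}\ell_k^{d-2}}\,\gamma_X .$$
Set $h_i=1$ on $P_i$ and $h_i=0$ off $U_i$. Set $\gamma=1$ outside the ducts. The choice of $q$ gives $\gamma\asymp1$.

We have $qM=1/(M-4d)<1$, so $qM=q^\beta$ for some $\beta\in(0,1)$. On $X$,
$$|\nabla h_i|\asymp(qM)^k\asymp h_i^\beta .$$
This is (J2).

The definitions of $h_i$ agree on inlets and outlets. They also agree on cell walls, where by the claim they depend only on the distance to $A_i^k$. Thus each $\max(h_i,q^k)$ is Lipschitz, with gradient bounded independently of $k$. So $h_i$ is Lipschitz, and (J1) holds.

Finally, summing over ducts gives
$$\int_{W_i^k\setminus P_i}\gamma\nabla h_i\cdot\nabla u=\sigma_i(u)-\sigma_i^k(u).$$
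Letting $k\to\infty$ and using (6) proves (J3). This completes the proof of Proposition 6. ∎

## 4. Transplantation

### 4.1. Each lake contains an exact string

On $D_i$ define
$$m=\gamma\,|\nabla h_i|^2\,h_i^{-2\beta}. \tag{7}$$
By (J2), $m\asymp1$. This choice makes the one-dimensional reduction valid at all frequencies at once.

Call $f:[0,1]\to\mathbb R$ a *profile* if it is absolutely continuous and $|f'(t)|\le Ct^{-\beta}$ for some $C$.

**Lemma 7.** *For each Lipschitz $u$ and each $i$ there is a unique profile $\bar u_i$ such that*
$$\int_{D_i}\phi(h_i)\,u\,\gamma|\nabla h_i|^2=\int_0^1\phi\,\bar u_i\,dt,\qquad\int_{D_i}\phi(h_i)\,\gamma\nabla h_i\cdot\nabla u=\int_0^1\phi\,\bar u_i'\,dt \tag{8}$$
*for all Borel $\phi$ for which the respective left side converges absolutely. It satisfies $\bar u_i(0)=\nu(u)$ and $\bar u_i(1)=\sigma_i(u)$.*

*Conversely, if $f$ is a profile, then $f\circ h_i$ is Lipschitz and its $i$-th profile is $f$.*

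*Proof.* Drop the index $i$. For $F\in C^1[0,1]$, apply (J3) to $F(h)u$:
$$\int_DF'(h)\,u\,\gamma|\nabla h|^2+\int_DF(h)\,\gamma\nabla h\cdot\nabla u=F(1)\sigma(u)-F(0)\nu(u). \tag{9}$$
Taking $u=1$ shows that $h$ pushes the measure $\gamma|\nabla h|^2dx$ forward to $dt$.

By (J2), $|\gamma\nabla h\cdot\nabla u|\le Ch^{-\beta}\gamma|\nabla h|^2$. So $h$ pushes $\gamma\nabla h\cdot\nabla u\,dx$ forward to a measure $\psi\,dt$ with $|\psi|\le Ct^{-\beta}$. Define
$$\bar u(t)=\nu(u)+\int_0^t\psi.$$
The second identity in (8) holds by definition, and $\bar u(1)=\sigma(u)$ by (J3). Integrating by parts in (9) gives the first identity for $\phi=F'$. Hence it holds as an identity of measures. It also determines $\bar u$ uniquely.

For the converse, preimages of null sets under $h$ are null in $D$, so the chain rule applies. By (J2), the Lipschitz functions $f(\max(h,\epsilon))$ have gradients bounded independently of $\epsilon$. They converge uniformly to $f\circ h$, which is therefore Lipschitz. The first identity in (8) shows that its profile is $f$. ∎

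### 4.2. The tree

Let $S_i$ be the homothety of ratio $\lambda$ taking $P$ to $P_i$, for $1\le i\le N$. For a word $\alpha$ in these letters, including the empty word $\varnothing$, define $S_\varnothing=\mathrm{id}$ and $S_{\alpha i}=S_\alpha\circ S_i$. Put
$$P_\alpha=S_\alpha P,\qquad D_{\alpha,i}=S_\alpha D_i,\qquad h_{\alpha,i}=h_i\circ S_\alpha^{-1}\qquad(0\le i\le N).$$
The cubes $P_\alpha$ with $|\alpha|=k$ have total volume $\lambda^k$. So the lakes $D_{\alpha,i}$ partition $P$ up to a null set. Redefine $\gamma$ and $m$ on $P$ by copying their values from $D_i$ to $D_{\alpha,i}$ with $S_\alpha$. We still have $\gamma\asymp1$ and $m\asymp1$.

Let $\mathcal D$ be the space of Lipschitz functions on $P$ that, for some $k$, are constant on each $P_\alpha$ with $|\alpha|=k$.

This space is dense in $H^1(P)$. Indeed, given a smooth $u$, use a cutoff to replace it near each such cube by its value at the centre. The change has gradient at most $C\|\nabla u\|_\infty$ and is supported on a set of measure $O(\lambda^k)$.

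For $u\in\mathcal D$, let $\bar u_{\alpha,i}$ be the $i$-th profile of $u\circ S_\alpha$. By Lemma 7, the family $f_{\alpha,i}=\bar u_{\alpha,i}$ satisfies
$$\begin{gathered}f_{\alpha,i}(0)\text{ is independent of }i,\qquad f_{\alpha,i}(1)=f_{\alpha i,0}(1)\quad(i\ge1),\\ f_{\alpha,i}\text{ is constant for all large }|\alpha|.\end{gathered} \tag{10}$$

Conversely, a family of profiles satisfying (10) defines a function $F\in\mathcal D$ equal to $f_{\alpha,i}\circ h_{\alpha,i}$ on $D_{\alpha,i}$. To see this, note that on $P_\alpha\setminus\bigcup_i\operatorname{int}P_{\alpha i}$ it is the Lipschitz function
$$f_{\alpha,0}(0)+\sum_i\big(f_{\alpha,i}\circ h_{\alpha,i}-f_{\alpha,i}(0)\big),$$
and that these pieces agree on the cube boundaries. Call such an $F$ a *tree function*.

Every $u\in\mathcal D$ therefore splits uniquely as
$$u=F+z, \tag{11}$$
where $F$ is the tree function with the same profiles as $u$, and all profiles of $z$ vanish. In particular, $z=0$ on all $P_\alpha$ with $|\alpha|$ large.

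Let $w$ be a bounded weight of the form $w_{\alpha,i}\circ h_{\alpha,i}$ on each lake, and write
$$\mathcal E_w(u,v)=\int_Pw^2\gamma\nabla u\cdot\nabla v,\qquad\mathcal M_w(u,v)=\int_Pw^2m\,uv .$$
For a tree function $F$ and any $u\in\mathcal D$, scaling (8) and using (7) gives
$$\begin{aligned}\mathcal E_w(F,u)&=\sum_{\alpha,i}\lambda^{(d-2)|\alpha|}\int_0^1w_{\alpha,i}^2\,f_{\alpha,i}'\,\bar u_{\alpha,i}'\,dt,\\ \mathcal M_w(F,u)&=\sum_{\alpha,i}\lambda^{d|\alpha|}\int_0^1w_{\alpha,i}^2\,f_{\alpha,i}\,\bar u_{\alpha,i}\,t^{-2\beta}\,dt .\end{aligned} \tag{12}$$
Thus **the splitting (11) is orthogonal for both forms, for every such weight.**

Pair the letters by $1^*=2$, $2^*=1$, $3^*=4$, and so on, and put $0^*=0$. Define an involution of the set of lakes by
$$(\varnothing,i)^*=(\varnothing,i^*),\qquad(j\alpha,i)^*=(j^*\alpha,i).$$
Permuting profiles by this involution preserves (10) and the word lengths in (12). Write $F^*$ for the resulting tree function. It equals $F$ on $D_0$.

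### 4.3. An odd weight

Put $Z=\mathbb R^d\setminus U_0$. This is a compact subset of $\operatorname{int}P$ of positive measure. Up to a null set, it is the union of all lakes other than $D_0$.

**Lemma 8.** *There is a Lipschitz function $g$ on $P$, of the form $g_{\alpha,i}\circ h_{\alpha,i}$ on each lake, such that $g^*=-g$, $g=0$ on $P\setminus Z$, and $g\ne0$ a.e. on $Z$. Moreover,*
$$\int_P\gamma\nabla g\cdot\nabla u=0 \tag{13}$$
*for every Lipschitz $u$ that vanishes on all $P_\alpha$ with $|\alpha|$ large.*

*Proof.* We take affine profiles. For the empty word put
$$g_{\varnothing,0}=0,\qquad g_{\varnothing,j}(t)=(-1)^jt\quad(j\ge1).$$
If $\alpha$ has length $k\ge1$ and first letter $j$, prescribe the slopes
$$g_{\alpha,0}'=-(-1)^jN\lambda^k,\qquad g_{\alpha,i}'=(-1)^j\lambda^k\quad(i\ge1).$$
The matching conditions in (10) fix the additive constants.

Setting all slopes beyond a given depth to zero gives tree functions. Their gradients are uniformly bounded, since the slopes at depth $k$ are $O(\lambda^k)$, and they converge uniformly. So the limit $g$ is Lipschitz. Clearly $g^*=-g$. Along the branch with first letter $j$, the function $(-1)^jg$ increases from zero as one moves inward. So $g\neq0$ on every lake except $D_0$.

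By (J3), the left side of (13) is the finite sum
$$\sum_{\alpha,i}\lambda^{(d-2)|\alpha|}\,g'_{\alpha,i}\,(\sigma_i-\nu)(u\circ S_\alpha).$$
The terms containing $\nu$ cancel, because $\sum_ig'_{\alpha,i}=0$ for each $\alpha$. The mean of $u$ over $\partial P$ has coefficient $g'_{\varnothing,0}=0$. For $|\alpha|=k$, the mean over $\partial P_{\alpha i}$ has coefficient
$$\lambda^{(d-2)k}g'_{\alpha,i}+\lambda^{(d-2)(k+1)}g'_{\alpha i,0}=\pm\lambda^{(d-1)k}(1-N\lambda^{d-1})=0 .\qquad∎$$

Set
$$w_\pm=1\pm\frac{g}{2\|g\|_\infty}\in\big[\tfrac12,\tfrac32\big].$$
Our two basic media are $(w_+^2\gamma,\ w_+^2m)$ and $(w_-^2\gamma,\ w_-^2m)$.

### 4.4. The intertwining operator

**Proposition 9.** *There is a linear bijection $T$ of $H^1(P)$ such that $Tu=u$ on $P\setminus Z$ and*
$$\int_Zw_-^2\gamma|\nabla Tu|^2=\int_Zw_+^2\gamma|\nabla u|^2,\qquad\int_Zw_-^2m\,(Tu)^2=\int_Zw_+^2m\,u^2 . \tag{14}$$

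*Proof.* For $u=F+z\in\mathcal D$ as in (11), define
$$Tu=F^*+\frac{w_+}{w_-}\,z .$$
On each lake, the ratio $w_+/w_-$ is a function of $h_{\alpha,i}$. So by (8), all profiles of $\tilde z=(w_+/w_-)z$ vanish, and $F^*+\tilde z$ is the splitting (11) of $Tu$. Hence $T$ is a bijection of $\mathcal D$. Its inverse is given by the same formula with $w_+$ and $w_-$ exchanged. Also $Tu=u$ on $P\setminus Z$.

*Tree parts.* The involution exchanges $w_+$ and $w_-$. So (12) gives
$$\mathcal E_{w_-}(F^*,F^*)=\mathcal E_{w_+}(F,F),\qquad\mathcal M_{w_-}(F^*,F^*)=\mathcal M_{w_+}(F,F).$$

*Remainders.* For $w=w_\pm$ we have the pointwise identity
$$w^2|\nabla z|^2=|\nabla(wz)|^2-\nabla w\cdot\nabla(wz^2).$$
The function $wz^2$ is admissible in (13). Therefore
$$\mathcal E_w(z,z)=\int_P\gamma|\nabla(wz)|^2,\qquad\mathcal M_w(z,z)=\int_Pm\,(wz)^2 .$$
The same formulas hold for $\tilde z$. Since $w_-\tilde z=w_+z$, both forms agree on the remainders.

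By orthogonality,
$$\mathcal E_{w_-}(Tu,Tu)=\mathcal E_{w_+}(u,u),\qquad \mathcal M_{w_-}(Tu,Tu)=\mathcal M_{w_+}(u,u).$$
By density, $T$ extends to a bijection of $H^1(P)$ with the same properties. The integrals over $P\setminus Z$ coincide, and subtracting them gives (14). ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** Cover half the measure of $O$ by finitely many disjoint closed cubes contained in $O$. Remove from each the corresponding homothetic copy of $Z$. What remains is open, and its measure has decreased by a fixed factor. Repeating gives disjoint copies $Z_1,Z_2,\dots$ of $Z$ that fill $O$ up to a null set. Their enclosing cubes lie in $O$.

For each sequence $\epsilon\in\{+,-\}^{\mathbb N}$, put on $Z_j$ the rescaled copy of $(w_{\epsilon_j}^2\gamma,\ w_{\epsilon_j}^2m)$. Keep the prescribed medium outside $O$.

The bounds on $O$ depend only on $d$, and the wave speed does not depend on $\epsilon$. Since $w_+\ne w_-$ a.e. on $Z$, different sequences give different media. The two constant sequences give coefficients that differ a.e. on $O$. This proves assertions 1 and 3.

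Given two sequences, let $T_j$ be the rescaled copy of $I$, $T$ or $T^{-1}$, according to their $j$-th signs. Extend $R_ju=T_ju-u$ by zero outside its cube. It belongs to $H^1(\Omega)$ and vanishes off $Z_j$.

Each identity in (14) is invariant under scaling. So $R_ju$ depends only on $u|_{Z_j}$, and
$$\|R_ju\|_{H^1}^2\le C\int_{Z_j}\big(u^2+|\nabla u|^2\big)$$
with $C$ independent of $j$. The sum in $u+\sum_jR_ju$ is therefore orthogonal and converges in $H^1(\Omega)$.

The resulting function agrees with $T_ju$ on $Z_j$ and with $u$ elsewhere, and so does its gradient, almost everywhere. Summing (14) and polarizing gives (2). The same construction with the $T_j^{-1}$ gives the inverse operator. This proves assertion 2. ∎

**Proof of Corollary 2.** The function $Tu-u$ has compact support in $\Omega$. So $T$ preserves $H_0^1(\Omega)$ and boundary traces. By (2), it extends to a unitary map $L^2(m\,dx)\to L^2(m'\,dx)$.

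(a) The weak form of (1) is
$$\frac{d^2}{dt^2}\mathcal M(p,\phi)+\mathcal E(p,\phi)=\langle f,\phi\rangle .$$
If $f$ is supported outside $\overline O$, then $\langle f,T\phi\rangle=\langle f,\phi\rangle$. So if $p$ is the causal solution for one medium, then $Tp$ is the causal solution for the other. The two agree outside $O$.

This includes the first-order acoustic system of [BSS]. With volume source $g$ and body force $\mathbf f$, it gives (1) with $f=\partial_tg-\operatorname{div}(\mathbf f/\rho)$. The velocities agree outside $\overline O$ as well, because $\rho\,\partial_t\mathbf v=-\nabla p+\mathbf f$.

(b) The Neumann data of a solution $p$, tested against the trace of $\phi\in H^1(\Omega)$, are $\mathcal M(\partial_t^2p,\phi)+\mathcal E(p,\phi)$. By (2), $Tp$ solves the second equation with the same Dirichlet and Neumann data. The same argument applies to $\mathcal E-\omega^2\mathcal M$. In particular, $T$ maps an orthonormal eigenbasis to an orthonormal eigenbasis, preserving eigenvalues and Cauchy data.

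(c) Given a scattering solution, replace its restriction to the ball by its image under $T$. By (b), this is a scattering solution for the second medium, and it has the same exterior field. ∎

## 6. Complements

### Two further consequences of the junction

**Proposition 10.** *Let $d\ge3$.*

*(a) Any medium equal to the pair $(\gamma,m)$ of Section 4.2 on $Z\Subset\Omega$ has infinitely many linearly independent eigenfunctions supported in $Z$.*

*(b) For the coefficient $\gamma$ of Proposition 6, the elliptic measures of the disjoint domains $U_1,\dots,U_N$ are all mutually absolutely continuous with $\nu$.*

Part (a) shows that the controllability underlying the boundary control method fails with infinite codimension. Part (b) is impossible for the Laplacian, even with three domains, by Tsirelson's theorem [Ts]; see also [TV].

*Proof.* (a) By (12) with $w=1$, the map $u\mapsto\frac12(F-F^*)$ extends to a projection that is symmetric for both forms. Its range is infinite dimensional and consists of functions supported in $Z$. So it reduces the wave operator, whatever the medium is outside $Z$. On that range the resolvent is compact, by Rellich's theorem.

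(b) Let $u$ be Lipschitz, and let $v$ be $\gamma$-harmonic in $U_i$ with $v-u\in H_0^1(U_i)$. By (J3) and density,
$$\int\gamma\nabla h_i\cdot\nabla(v-u)=\sigma_i(v-u).$$
Since $h_i\in H_0^1(U_i)$, we also have $\int\gamma\nabla h_i\cdot\nabla v=0$. Combining these with (J3) gives $\sigma_i(v)=\nu(u)$. So the elliptic measure of $U_i$, averaged over poles distributed by $\sigma_i$, equals $\nu$. Harnack's inequality finishes the proof. ∎

### Uniqueness in the plane

Astala and Päivärinta [AP] proved that, on a bounded simply connected planar domain, the static Dirichlet-to-Neumann map determines any measurable scalar conductivity bounded above and below. The standard substitution by a positive solution turns this into the following statement.

**Proposition 11.** *On a bounded simply connected Lipschitz domain $\Omega\subset\mathbb R^2$, the Dirichlet-to-Neumann map of (1) on $(0,\infty)\times\partial\Omega$ determines $\rho$ and $\kappa$.*

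*Proof.* Laplace transformation in time gives the Dirichlet-to-Neumann map $\Lambda(s)$ of $-\operatorname{div}\gamma\nabla+s^2m$ for every $s>0$, and by continuity for $s=0$. By [AP], $\gamma$ is determined.

Let $w$ solve $\operatorname{div}(\gamma\nabla w)=s^2mw$ with trace $1$. The maximum principle and the standard $L^\infty$ estimate give $0\le1-w\le Cs^2$. Given two media, fix $s>0$ so that $w\ge\frac12$ for both.

For bounded $z\in H^1(\Omega)$ with Lipschitz trace $\phi$, the pointwise identity used in Proposition 9 gives
$$\int_\Omega\gamma w^2|\nabla z|^2=\int_\Omega\big(\gamma|\nabla(wz)|^2+s^2m(wz)^2\big)-\langle\Lambda(s)1,\phi^2\rangle .$$
Minimizing over $z$ shows that the conductivity $\gamma w^2$ has boundary energy $\langle\Lambda(s)\phi,\phi\rangle-\langle\Lambda(s)1,\phi^2\rangle$. By [AP] again, $\gamma w^2$ is determined. Hence so are $w$ and $m=\operatorname{div}(\gamma\nabla w)/(s^2w)$. ∎

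### What is not proved

The media of Theorem 1 share one rough wave speed. So density and bulk modulus are undetermined even when the speed is known in advance. Whether the speed itself is always determined in this class remains open. The construction also does not give small contrast or continuous coefficients, and we do not claim that the common data are those of a homogeneous medium.
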